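# Three favourite sites: universality for recurrent random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simple random walk on $\mathbb Z$ or $\mathbb Z^2$ has three favourite sites infinitely often, and four only finitely often. Hao, Li, Okada and Zheng asked whether this extends to all periodic planar lattices and to more general walks. We prove it for every bounded-degree graph quasi-isometric to $\mathbb Z^2$, for every centred finite-variance walk on $\mathbb Z^2$, and for every centred walk on $\mathbb Z$ with a moment of order greater than one. Recurrence alone is not enough: for each integer $r\ge3$ we exhibit a symmetric recurrent walk on $\mathbb Z$ for which the answer is exactly $r$.

## 1. Introduction

Let $S$ be an irreducible Markov chain on a countably infinite set $V$, started at an arbitrary site $o$. Put $L_n(x)=\#\{0\le k\le n:S_k=x\}$, and let $\mathcal K_n$ be the set of *favourite sites*, those at which $L_n$ is maximal. Define
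$$T_h=\min\{n:\max_xL_n(x)=h\},\qquad M_h^r=\{\exists n:\ \max_xL_n(x)=h,\ |\mathcal K_n|=r\}.$$
The number $|\mathcal K_n|$ equals one at each $T_h$ and increases by at most one per step. So for a recurrent chain, $\limsup_n|\mathcal K_n|\ge r$ exactly when $M_h^r$ occurs for infinitely many $h$.

### Previous results

Erdős and Révész [1] asked which values of $|\mathcal K_n|$ occur infinitely often. For simple random walk on $\mathbb Z$, Tóth [2] proved $\limsup|\mathcal K_n|\le3$, and Ding and Shen [3] proved equality. Both proofs use the Ray–Knight representation, which relies on nearest-neighbour steps.

Hao, Li, Okada and Zheng [4] proved $\limsup|\mathcal K_n|=3$ for simple random walk on $\mathbb Z^2$, and found the growth rate of $|\mathcal K_n|$ in dimensions $d\ge3$. In the plane they bound the cost of each extra favourite at level $h$ by $h^{-\kappa}$ with $\kappa$ slightly above $1/3$, against a lower bound of order $h^{-1/2}$. Their proof uses the structure of the square lattice. They conjecture the same behaviour on all periodic planar lattices and ask [4, Remark 1.4]:

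> Can one develop an argument which is more robust and works on all lattices (and more general walks)?

The question of Erdős and Révész has also been studied for asymmetric simple walk [5], persistent walk [6] and biased walks on trees [7]. All of these are nearest-neighbour models.

### New results

A *random walk on $\mathbb Z^d$* means an irreducible walk with i.i.d. steps distributed as $\xi$.

**Theorem 1.** *Almost surely $\limsup_n|\mathcal K_n|=3$ in each of the following cases.*

*(a) Simple random walk on a connected bounded-degree graph quasi-isometric to $\mathbb Z^2$, and in particular on any doubly periodic planar lattice. Edge conductances bounded away from $0$ and $\infty$ are allowed.*

*(b) Any random walk on $\mathbb Z^2$ with mean zero and finite variance.*

*(c) Any random walk on $\mathbb Z$ with mean zero and $\mathbb E|\xi|^\alpha<\infty$ for some $\alpha>1$.*

*The bound $\limsup_n|\mathcal K_n|\le3$ also holds for simple random walk on every infinite connected graph whose balls of radius $R\ge1$ have at most $CR^2$ vertices. This includes every infinite connected subgraph of $\mathbb Z^2$.*

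**Theorem 2.** *Let $0<\beta\le1$. If a symmetric random walk on $\mathbb Z$ has $\mathbb P(\xi=x)\asymp x^{-2}\log^{1-\beta}(2+|x|)$ for $x\neq0$, then it is recurrent, and almost surely*
$$\limsup_n|\mathcal K_n|=2+\lfloor1/\beta\rfloor .$$

Both theorems follow from a general result. A *path* is a finite sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ whose *weight* $w(\gamma)=\prod_i\mathbb P_{\gamma_{i-1}}(S_1=\gamma_i)$ is positive. A *loop rooted at $x$* is a path with $n\ge1$, $\gamma_0=\gamma_n=x$, and $\gamma_0,\dots,\gamma_{n-1}$ distinct. For real $n\ge2$ let
$$g_n(x)=\sum_{k\ge0}(1-1/n)^k\,\mathbb P_x(S_k=x).$$
We use three hypotheses, with $\beta>0$ and constants independent of $x$.

- **(L)** There is a total order on $V$ such that each $x$ is the root and the smallest site of a loop $\lambda_x$ with at most $\ell$ sites and weight at least $p_0>0$.
- **(R$_\beta$)** For each $x$ and real $m\ge2$ there is a set $B(x,m)\ni x$ of at most $m$ sites such that $\mathbb P_x(S\text{ leaves }B(x,m)\text{ before returning to }x)\le C(\log m)^{-\beta}$.
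- **(G$_\beta$)** $g_n(x)\le C(\log n)^\beta$ for all $x$ and $n\ge2$.

The chain leaves every finite set, so (R$_\beta$) implies recurrence. For $h\ge3$ put
$$\Delta_h=\begin{cases}\sqrt h,&\beta>1,\\ \sqrt h\,\log h,&\beta=1,\\ h^{1/(1+\beta)},&\beta<1.\end{cases}$$
Let $(\mathcal F_n)$ be the natural filtration of $S$.

**Theorem 3.** *Assume (L) and (R$_\beta$), and fix $r\ge2$. The following estimates hold for all large $h$.*

*(i) $\mathbb P(M_h^r)\le C(\Delta_h/h)^{r-1}$. Almost surely $\limsup_n|\mathcal K_n|\le\max\{3,\,2+\lfloor1/\beta\rfloor\}$.*

*(ii) If $\beta\le1$ and (G$_\beta$) holds, then $\mathbb P(M_h^r\mid\mathcal F_{T_h})\ge c\,h^{-(r-1)\beta/(1+\beta)}$. Almost surely $\limsup_n|\mathcal K_n|=2+\lfloor1/\beta\rfloor$.*

*(iii) If $\beta>1$ and $S$ is a random walk on $\mathbb Z$, then $\mathbb P(M_h^r)\ge c\,h^{-(r-1)/2}$. Almost surely $\limsup_n|\mathcal K_n|=3$.*

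The bounds match up to constants in (iii), and in (ii) when $\beta<1$. A logarithmic gap remains when $\beta=1$. For simple random walk on $\mathbb Z^2$, part (i) improves the exponent $\kappa$ of [4] to the optimal value $1/2$, up to this logarithm.

### Method

The key idea of Ding and Shen [3] is that a configuration with a tie has many local perturbations of comparable probability, and the tie can be recovered from each of them. They push local times down, in the Ray–Knight representation, to decorrelate two ties.

We perform such perturbations on the path itself, by inserting and deleting loops. Pushing up gives the upper bound (Section 4). Pushing down gives the decorrelation, as in [3] (Section 6). The perturbations are cheap only if favourite sites carry a typical number of loops, which we prove by a multiscale resampling argument (Section 3).

From [4] we take the use of short loops as an adjustable part of the local time, and the strategy of avoiding existing favourites in Section 5. The double counting in Section 2 is in the spirit of Kesten [8]. Loop removal is also used in [9], for transient walks.

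Constants $c,C$ may depend on the chain and on fixed parameters such as $r$. They never depend on sites or levels.

## 2. Loop surgery

For a set $\Gamma$ of paths, let $w(\Gamma)=\sum_{\gamma\in\Gamma}w(\gamma)$. If all its paths start at $o$, then
$$w(\Gamma)=\mathbb E\,\#\{n:S[0,n]\in\Gamma\}.\tag{1}$$
Let $L_\gamma(x)$ be the number of visits of $\gamma$ to $x$. For a loop $\omega$ rooted at $x$, let $k_\gamma(\omega)$ be the number of occurrences of $\omega$ as a consecutive subpath of $\gamma$. Define the *discrepancy*
$$D_\gamma(\omega)=k_\gamma(\omega)-w(\omega)L_\gamma(x).$$

An *insertion* of $\omega$ splices it in at any one visit to $x$. A *deletion* contracts any one occurrence of $\omega$ to the point $x$. Both operations preserve the endpoints of the path. They change the local time by $\pm1$ on the sites of $\omega$, and nowhere else. Moreover:

**(D)** *One such operation changes each $D_\gamma(\omega')$ by at most $3$. It leaves $D_\gamma(\omega')$ unchanged if $\omega$ and $\omega'$ are disjoint.*

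To see this, cut $\gamma$ at its visits to the root of $\omega'$. The occurrences of $\omega'$ are the pieces equal to $\omega'$. An insertion alters one piece or replaces one piece by two, so $k_\gamma(\omega')$ changes by at most $2$. If the loops are disjoint, the altered piece contains $x$ both before and after the operation, so it differs from $\omega'$.

**Lemma 4.** *Fix a list of $s$ operations, each the insertion or deletion of a specified loop of weight at least $p_0$. Let $\Gamma$ be a set of paths such that, for every $\gamma\in\Gamma$ and every listed loop $\omega$,*
$$L_\gamma(\text{root of }\omega)\ge h/2,\qquad|D_\gamma(\omega)|\le Q.$$
*Let $\Gamma'$ be the set of all paths obtainable from $\Gamma$ by performing the operations in order. If $Q+3s\le p_0h/8$, then*
$$w(\Gamma')\ge\exp\Big(-\frac{8s(Q+3s)}{p_0h}\Big)\,w(\Gamma).$$

*Proof.* Consider a single operation, with loop $\omega$, root $x$ and $p=w(\omega)$. Insertion is a bijection from paths with a marked visit to $x$ onto paths with a marked occurrence of $\omega$. It multiplies the weight by $p$ and increases both $L(x)$ and $k(\omega)$ by one.

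Share the weight of each resulting path equally among its possible marks. This gives, for one insertion and one deletion respectively,
$$w(\Gamma')\ge\sum_{\gamma\in\Gamma}w(\gamma)\frac{pL_\gamma(x)}{k_\gamma(\omega)+1},\qquad w(\Gamma')\ge\sum_{\gamma\in\Gamma}w(\gamma)\frac{k_\gamma(\omega)}{p(L_\gamma(x)-1)}.$$

Before each of the $s$ operations we have $L(x)-1\ge h/4$ and, by (D), $|D(\omega)|+1\le Q+3s$. Both ratios are therefore at least $1-\eta\ge e^{-2\eta}$, where $\eta=4(Q+3s)/(p_0h)\le1/2$. Multiply the $s$ bounds. ∎

## 3. Leading sites have typical excursions

Assume (L) and (R$_\beta$) throughout Sections 3–6.

**Lemma 5.** $\sup_x\mathbb E_xT_h\le\exp(Ch^{1/(1+\beta)})$.

*Proof.* We may assume $h$ is large. Put $m=\exp(h^{1/(1+\beta)})$. By (R$_\beta$), the first $h$ excursions from $x$ all stay in $B(x,m)$ with probability at least
$$(1-Ch^{-\beta/(1+\beta)})^h\ge\exp(-2Ch^{1/(1+\beta)}).$$
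On this event $T_h\le hm$, because up to time $T_h$ at most $m$ sites are visited, each at most $h$ times. Now apply the Markov property at multiples of $\lceil hm\rceil$. ∎

Let $\sigma_x(j)$ be the time of the $j$-th visit to $x$, and let $e_j^x=S[\sigma_x(j),\sigma_x(j+1)]$. For fixed $x$ these excursions are i.i.d. and independent of $S[0,\sigma_x(1)]$. We write $e$ for a generic one.

Call $x$ an *$(h,R)$-leader* if it is among the first $R$ sites to reach local time $h$, and $\sigma_x(h)<T_{2h}$.

For each $x$, let $f_x\ge0$ be a function on excursions from $x$. Call the family $(f_x)$ *tame* if there are $a,C>0$ such that
$$\mathbb E\big[\exp(af_x(e));\,e\not\subset B\big]\le C\,\mathbb P(e\not\subset B)\tag{2}$$
for all $x$ and all finite sets $B$, including $B=\emptyset$. Uniformly bounded families are tame.

**Proposition 6.** *Fix $R$ and a tame family. For all $h\ge3$ and $t\ge0$,*
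$$\mathbb P\Big(\text{some $(h,R)$-leader $x$ has }\Big|\sum_{j=1}^{h-1}\big(f_x(e^x_j)-\mathbb Ef_x(e)\big)\Big|\ge t\Delta_h\Big)\le Ce^{-ct}.$$

The point of the proof is that resampling the excursions from $x$ that stay in a set $B$ changes the rank of $x$ by at most $|B|$. A union bound at that scale therefore costs only $R+|B|$.

*Proof.* **Step 1: scales.** Let $I\ge1$ be minimal with $2^I\ge h^{1/(1+\beta)}$. For a fixed $x$ put $B_0=\emptyset$, $B_I=V$, and
$$B_i=\{\text{sites of }\lambda_x\}\cup\bigcup_{j=1}^iB\big(x,\exp(2^j)\big)\qquad(1\le i<I).$$
These sets increase, and $|B_i|\le m_i:=\ell+2\exp(2^i)$ for $i<I$. We have $\varepsilon_i:=\mathbb P(e\not\subset B_i)\le C2^{-\beta i}$. Also $\mathbb P(e\subset B_i)\ge p_0$ for $i\ge1$.

Write $f=f_x$, $\mu=\mathbb Ef$, and $\mu_i=\mathbb E[f\mid e\subset B_i]$ for $i\ge1$. By (2), these means are bounded, and
$$|\mu_i-\mu|=\frac{|\mathbb E[f-\mu;\,e\not\subset B_i]|}{\mathbb P(e\subset B_i)}\le C\varepsilon_i.$$
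Set
$$f^{(0)}=f,\qquad f^{(i)}=f\mathbf 1_{\{e\not\subset B_i\}}+\mu_i\mathbf 1_{\{e\subset B_i\}},\qquad d_i=f^{(i-1)}-f^{(i)}.$$
Then $f-\mu=\sum_{i=1}^Id_i$. Each $d_i$ has mean zero and vanishes unless $e\subset B_i$. Hence $\mathbb E[d_i\mid e\subset B_i]=0$.

Furthermore $|d_i|\le C\varepsilon_{i-1}+(f+C)\mathbf 1_{\{e\not\subset B_{i-1}\}}$. So (2) gives
$$\mathbb E\big[d_i^2\exp(a|d_i|/2)\mid e\subset B_i\big]\le C\varepsilon_{i-1}\le C2^{-\beta i}.$$
Using $\exp(y)\le1+y+y^2\exp|y|$, we obtain
$$\mathbb E[\exp(\theta d_i)\mid e\subset B_i]\le\exp(C\theta^22^{-\beta i})\qquad(|\theta|\le a/2).\tag{3}$$

**Step 2: conditional concentration.** Let $\mathcal G_{x,i}$ be the $\sigma$-field generated by $S[0,\sigma_x(1)]$, the set of indices $j<h$ with $e_j^x\not\subset B_i$, and the excursions with those indices. Given $\mathcal G_{x,i}$, the remaining excursions with $j<h$ are i.i.d. with the law of $e$ conditioned on $e\subset B_i$.

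For $u\ge1$ define
$$H_{x,i}=\Big\{\Big|\sum_{j<h}d_i(e_j^x)\Big|>C_1u\big(\sqrt h\,2^{(1-\beta)i/2}+2^i\big)\Big\}.$$
For a large constant $C_1$, (3) and Chernoff's bound give
$$\mathbb P(H_{x,i}\mid\mathcal G_{x,i})\le2\exp(-u2^i).\tag{4}$$

**Step 3: counting candidates.** For $i<I$, let $F_{x,i}$ be the event that at time $\sigma_x(h)$ fewer than $R$ sites outside $B_i$ have local time at least $h$. Let $F_{x,I}=\{\sigma_x(1)<T_{2h}\}$. In both cases $F_{x,i}\in\mathcal G_{x,i}$, and $F_{x,i}$ holds if $x$ is an $(h,R)$-leader.

If $i<I$ and $F_{x,i}$ holds, then $x$ is among the first $R+m_i$ sites to reach level $h$. Thus $\sum_x\mathbf 1_{F_{x,i}}\le R+m_i$. Also $\sum_x\mathbf 1_{F_{x,I}}\le T_{2h}$. Together with Lemma 5, this gives
$$\sum_x\mathbb P(F_{x,i})\le\exp(C2^i)\qquad(1\le i\le I).$$

By (4), the probability that $H_{x,i}$ holds for some leader $x$ and some $i$ is at most
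$$\sum_{i\ge1}2\exp\big((C-u)2^i\big)\le C'e^{-u},$$
provided $u$ exceeds a large constant. Outside this event, the sum in the proposition is bounded in absolute value, for every leader, by
$$C_1u\sum_{i=1}^I\big(\sqrt h\,2^{(1-\beta)i/2}+2^i\big)\le Cu\Delta_h.$$
Take $u$ to be a small multiple of $t$. Bounded $t$ is covered by enlarging the constant. ∎

## 4. The upper bound: proof of Theorem 3(i)

Write $\Delta=\Delta_h$. Let $Y$ be the maximum of $|D_{S[0,\sigma_x(h)]}(\lambda_x)|$ over all $(h,r\ell)$-leaders $x$. For $f_x=\mathbf 1_{\{e=\lambda_x\}}$, this discrepancy differs by at most one from the sum in Proposition 6. Hence
$$\mathbb P(Y\ge t\Delta)\le Ce^{-ct}\qquad(t\in\mathbb R).\tag{5}$$

Let $\mathcal T$ be the set of paths $\gamma$ from $o$ whose maximal local time is $h$ and is attained on a set $W(\gamma)$ of exactly $r$ sites, including the endpoint. The event $M_h^r$ occurs exactly when some initial segment of $S$ lies in $\mathcal T$, and that segment is then unique. So $\mathbb P(M_h^r)=w(\mathcal T)$.

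For integers $t\ge1$ let
$$\mathcal T_t=\Big\{\gamma\in\mathcal T:\ (t-1)\Delta\le\max_{x\in W(\gamma)}|D_\gamma(\lambda_x)|<t\Delta\Big\}.$$
Put $t_0=\lfloor\log^2h\rfloor$. By (5), $\sum_{t>t_0}w(\mathcal T_t)\le Ce^{-ct_0}$, which decays faster than any power of $h$.

Fix $t\le t_0$ and let $J=\lfloor h/(t\Delta)\rfloor$. For large $h$ we have $1\le h/(2t\Delta)\le J\le\sqrt h\le\Delta$.

**Pushing up.** Take a set $W=\{x_1<\dots<x_r\}$ and a vector $\mathbf j\in\{1,\dots,J\}^r$. Let $\mathcal T_{t,W}=\{\gamma\in\mathcal T_t:W(\gamma)=W\}$. Let $\mathcal U_{W,\mathbf j}$ be the set of paths obtained from $\mathcal T_{t,W}$ by inserting $j_i$ copies of $\lambda_{x_i}$, for $i=1,\dots,r$ in turn.

Lemma 4 applies with $Q=t\Delta=o(h)$ and $s\le rJ$. Since $s(Q+3s)\le Ch$, it gives
$$w(\mathcal U_{W,\mathbf j})\ge c\,w(\mathcal T_{t,W}).\tag{6}$$
Every $\gamma'\in\mathcal U_{W,\mathbf j}$ has the following properties.

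1. At most $r\ell$ sites have local time at least $h$. They include $W$, and hence the endpoint.
2. All local times are at most $h+rJ<2h$.
3. Some $x\in W$ has $|D_{\gamma'}(\lambda_x)|\ge(t-1-3r)\Delta$, by (D).

**Recovering the tie.** Let $\mathcal U$ be the union of all the sets $\mathcal U_{W,\mathbf j}$. Given $\gamma'\in\mathcal U$, property 1 leaves at most $2^{r\ell}$ choices for $W$. Given $W$, the equations
$$L_{\gamma'}(x_i)-h=j_i+\sum_{k<i}j_k\mathbf 1_{\{x_i\in\lambda_{x_k}\}}$$
determine $\mathbf j$. This step uses the order in (L). Summing (6) over $W$ and $\mathbf j$ therefore gives
$$cJ^r\,w(\mathcal T_t)\le2^{r\ell}w(\mathcal U).\tag{7}$$

**The weight of the image.** Suppose $S[0,n]\in\mathcal U$. By properties 1 and 2, $n=\sigma_y(k)$ for one of the first $r\ell$ sites $y$ to reach level $h$ and some $k\in[h,h+rJ]$. So a trajectory has at most $r\ell(rJ+1)$ initial segments in $\mathcal U$.

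Moreover, the site $x$ in property 3 is an $(h,r\ell)$-leader. It receives at most $rJ$ visits in $(\sigma_x(h),n]$, and each changes $D(\lambda_x)$ by at most one. Thus $Y\ge(t-1-4r)\Delta$. By (1) and (5),
$$w(\mathcal U)\le CJe^{-ct}.$$

Combining this with (7) yields
$$w(\mathcal T_t)\le CJ^{1-r}e^{-ct}\le C\,t^{r-1}e^{-ct}(\Delta/h)^{r-1}.$$
Summing over $t$ proves the estimate in (i).

This estimate is summable in $h$ when $\beta\ge1$ and $r=4$. It is also summable when $\beta<1$ and $r>2+1/\beta$. The Borel–Cantelli lemma completes the proof. ∎

## 5. The lower bound for $\beta\le1$: proof of Theorem 3(ii)

Write $\mathbb P'$ for probability conditional on $\mathcal F_{T_h}$. Introduce a time $\zeta\ge T_h$ such that $\zeta-T_h$ is independent of $S$ and
$$\mathbb P(\zeta-T_h\ge k)=(1-1/n)^k,\qquad n=\exp(C_2h^{1/(1+\beta)}).$$
We regard the walk as killed after time $\zeta$. If $C_2$ is large, Lemma 5 gives
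$$\mathbb P'(\zeta<T_{h+1})\le n^{-1}\sup_x\mathbb E_xT_{h+1}\le\delta:=\exp(-h^{1/(1+\beta)}).$$
By (G$_\beta$),
$$q:=\inf_x1/g_n(x)\ge c\,h^{-\beta/(1+\beta)}.$$

Consider a walk started at $y\notin F$ and killed at the same rate. Decomposing at its last visit to $y$ gives
$$\mathbb P_y(\text{avoid }F\text{ until killed})\le g_n(y)\,\mathbb P_y(\text{avoid }F\cup\{y\}\text{ at positive times until killed}).\tag{8}$$

Let $\tau_j$ be the time at which the $j$-th distinct site reaches level $h$, so $\tau_1=T_h$. Let $F_j$ be the set of the first $j$ such sites, with $F_0=\emptyset$. Define
$$E_j^-=\{\tau_j\le\zeta,\ L_\zeta=h\text{ on }F_{j-1}\},\qquad E_j=\{\tau_j\le\zeta,\ L_\zeta=h\text{ on }F_j\}.$$
The event $E_1^-$ is certain, and $E_j^-\subset M_h^j$.

The strong Markov property at $\tau_j$, the lack of memory of $\zeta$, and (8) give $\mathbb P'(E_j)\ge q\,\mathbb P'(E_j^-)$.

On $E_j\setminus E_{j+1}^-$ we have $\zeta<\tau_{j+1}$, so the maximal local time at time $\zeta$ is still $h$. Hence $\mathbb P'(E_{j+1}^-)\ge\mathbb P'(E_j)-\delta$. By induction, for large $h$,
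$$\mathbb P'(M_h^r)\ge q^{r-1}-(r-1)\delta\ge c\,h^{-(r-1)\beta/(1+\beta)}.$$

For $r=2+\lfloor1/\beta\rfloor$ these bounds have an infinite sum. Since $M_h^r\in\mathcal F_{T_{h+1}}$, Lévy's conditional Borel–Cantelli lemma shows that $M_h^r$ occurs infinitely often almost surely. Part (i) gives the matching upper bound. ∎

## 6. The lower bound on $\mathbb Z$: proof of Theorem 3(iii)

When $\beta>1$, avoiding existing favourites is too expensive. We build ties between nearby sites instead.

By irreducibility there is a loop. Re-root and translate it to obtain a loop $\lambda$ whose root and smallest site is $0$. Let $\Lambda\subset\{0,\dots,b-1\}$ be its set of sites. We use (L) with $\lambda_x=x+\lambda$, $\ell=|\Lambda|$ and $p_0=w(\lambda)$.

Let $\mathcal C_z$ consist of the $\ell$ translates of $\lambda$ that pass through $z$, each re-rooted at $z$. They have weight $p_0$ and lie in $(z-b,z+b)$. No site $y\ne z$ lies on all of them, since that would force $(y-z)+\Lambda\subset\Lambda$.

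For $1\le i\le r$ put $z_i=z_i(x)=x+2b(i-1)$. Thus $z_1=x$, and the intervals $(z_i-b,z_i+b)$ are disjoint.

### 6.1. Sites near a favourite

Call a path $\gamma$ from $o$ with endpoint $x$ *$(h,K)$-good* if $L_\gamma(x)=h$, all other local times are smaller, and
$$L_\gamma(z_i)\ge h-K\sqrt h,\qquad|D_\gamma(\omega)|\le K\sqrt h\qquad(1\le i\le r,\ \omega\in\mathcal C_{z_i}).$$

**Lemma 7.** *For each $\varepsilon>0$ there is $K\ge1$ such that, for all large $h$, the path $S[0,T_h]$ is $(h,K)$-good with probability at least $1-\varepsilon$.*

*Proof.* The site $S_{T_h}$ is the $(h,1)$-leader, and $\Delta_h=\sqrt h$. For $i=1$, apply Proposition 6 to the indicators of the loops in $\mathcal C_x$.

Now fix $i\ge2$ and write $y=z_i(x)$. Let $N$ be the number of visits to $y$ in an excursion $e$ from $x$. Let $\rho<1$ be the probability, starting from $y$, of returning to $y$ before hitting $x$. It does not depend on $x$.

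We first check that $N$ is tame. We have $\mathbb P(N\ge j)\le\rho^{j-1}$, which gives (2) when $x\notin B$. When $x\in B$, write $N=N'+N''$, where $N'$ counts the visits before the first exit from $B$. The strong Markov property at that exit gives
$$\mathbb P(N''\ge j,\ e\not\subset B)\le\rho^{j-1}\,\mathbb P(e\not\subset B).$$
Decomposing at the first $j$ visits to $y$ gives
$$\mathbb P(N'\ge j,\ e\not\subset B)=\rho_B^{\,j-1}\,\mathbb P(N'\ge1,\ e\not\subset B),$$
where $\rho_B\le\rho$ is the probability of returning from $y$ to $y$ without hitting $x$ or leaving $B$. The Cauchy–Schwarz inequality now gives (2).

The walk is recurrent and counting measure is invariant, so $\mathbb EN=1$. The number of occurrences in $e$ of a given $\omega\in\mathcal C_y$ is at most $N$, so it is also tame. Its mean is $p_0$, because $\omega$ avoids $x$.

Apply Proposition 6 to these finitely many families. For a large constant $t$, with probability at least $1-\varepsilon/2$, the first $h-1$ excursions from $x=S_{T_h}$ contribute $h\pm t\sqrt h$ to each $L(z_i)$ and $p_0h\pm t\sqrt h$ to each $k(\omega)$.

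It remains to bound the visits to $y$ made before the first visit to $x$. Apply the strong Markov property at the first visit to each site $y$. The probability that some $y$ visited before $T_h$ has more than $\sqrt h$ visits before the first visit to $y-2b(i-1)$ is at most $\rho^{\sqrt h-1}\,\mathbb ET_h$. This tends to zero by Lemma 5, since $\beta>1$. ∎

### 6.2. First moment

Fix $\varepsilon$ and $K$ as in Lemma 7. Put $K_1=(2\ell+1)K+1$ and $K_2=K+3rK_1$. Let $\mathcal A_u$ be the set of paths $\gamma$ from $o$ such that, with $x$ the endpoint,
$$L_\gamma(z_i)=u,\qquad|D_\gamma(\lambda_{z_i})|\le K_2\sqrt u\qquad(1\le i\le r),$$
and all other local times are less than $u$.

Let $A_u$ be the event that an initial segment of $S$ lies in $\mathcal A_u$. That segment is unique, so $\mathbb P(A_u)=w(\mathcal A_u)$. Also $A_u\subset M_u^r$.

**Lemma 8.** *There is $c>0$ such that, for every $m$, every $E\in\mathcal F_m$ and all $u\ge u_0(m)$,*
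$$\mathbb P(A_u\cap E)\ge c\,u^{-(r-1)/2}\,(\mathbb P(E)-\varepsilon).$$

*Proof.* Put $h=u-\lceil2\ell K\sqrt u\rceil$, and take $u$ so large that $m\le\sqrt h$. The $(h,K)$-good paths whose first $m$ steps realise $E$ have total weight at least $\mathbb P(E)-\varepsilon$.

Their deficits $a_i=h-L_\gamma(z_i)$ satisfy $a_1=0$ and $0\le a_i\le K\sqrt u$. So some fixed deficit vector is shared by a subfamily $\Gamma$ with
$$w(\Gamma)\ge(K\sqrt u+1)^{-(r-1)}(\mathbb P(E)-\varepsilon).$$

For each $i$, insert $n_i=u-h+a_i\le K_1\sqrt u$ loops rooted at $z_i$, divided as evenly as possible among the $\ell$ loops of $\mathcal C_{z_i}$. Make all insertions in the part of the path from time $m$ onwards.

Apply Lemma 4 to that part, separately for each choice of the first $m$ steps and of the endpoint $x$. Here $Q=(K+1)\sqrt h$ and $s\le rK_1\sqrt u$. Both choices can be read from the resulting path. The resulting paths therefore have total weight at least $c\,w(\Gamma)$, with $c$ independent of $m$ and $E$. They all realise $E$.

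We check that they lie in $\mathcal A_u$. Each $z_i$ now has local time $u$. Any other site of $(z_i-b,z_i+b)$ is missed by one of the loops of $\mathcal C_{z_i}$, so its local time is at most
$$h+n_i-\lfloor n_i/\ell\rfloor\le u+a_i-\lfloor2K\sqrt u\rfloor<u.$$
All remaining local times are unchanged. The discrepancy bounds follow from (D). ∎

Taking $\varepsilon=1/2$ and $E$ the certain event gives $\mathbb P(M_u^r)\ge c\,u^{-(r-1)/2}$, the estimate in (iii).

### 6.3. Second moment

From now on $r=3$. By Theorem 3(i), $\mathbb P(A_u)\le C/u$.

**Lemma 9.** *For all large $u$ and all $v>u$,*
$$\mathbb P(A_u\cap A_v)\le\frac C{uv}+\frac C{u(v-u)}.$$

*Proof.* On $A_u\cap A_v$, write the two initial segments as $\gamma_1\in\mathcal A_u$ and $\gamma_1\gamma_2\in\mathcal A_v$. Let their endpoints be $x$ and $x'$.

**Distant ties: $|x-x'|\ge5b$.** This is the perturbation argument of Ding and Shen. Fix $\gamma_2$, and with it $x$ and $x'$. For $j_2,j_3\in\{1,\dots,\lfloor\sqrt u\rfloor\}$, delete $j_2$ copies of $\lambda_{z_2(x)}$ and $j_3$ copies of $\lambda_{z_3(x)}$ from $\gamma_1$. By Lemma 4, the set of resulting paths $\gamma_1^*$ has at least $c$ times the weight of the set of possible $\gamma_1$.

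The deletions only lower local times, and the deleted loops are disjoint from all the loops $\lambda_{z_i(x')}$. By (D), $\gamma_1^*\gamma_2\in\mathcal A_v$.

The concatenation $\gamma_1^*\gamma_2$ determines $\gamma_1^*$, $\gamma_2$, $j_2$ and $j_3$. Indeed, $\gamma_1^*$ ends at the first time any site reaches level $u$, that site is $x$, and $j_i=u-L_{\gamma_1^*}(z_i(x))$. Summing over $\gamma_2$, $j_2$ and $j_3$ therefore gives
$$c\lfloor\sqrt u\rfloor^2\,\mathbb P(A_u\cap A_v,\ |x-x'|\ge5b)\le w(\mathcal A_v)\le C/v.$$

**Nearby ties: $|x-x'|<5b$.** Condition on $\gamma_1$ and fix one of the fewer than $10b$ possible sites $x'$. The event $A_v$ with endpoint $x'$ requires $z_2(x')$ and $z_3(x')$ to have local time exactly $v$ at time $\sigma_{x'}(v)$.

The stopping time $\sigma_{x'}(u+1)$ comes after the end of $\gamma_1$. Between this time and $\sigma_{x'}(v)$, the pair of local times increases by $Z_1+\dots+Z_{v-u-1}$. The vectors $Z_k\in\mathbb Z^2$ are i.i.d., independent of the past, and their law does not depend on $x'$. We claim that
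$$\sup_{y\in\mathbb Z^2}\mathbb P(Z_1+\dots+Z_n=y)\le C/(n+1).\tag{9}$$

Choose one excursion from $x'$ visiting $z_2(x')$, and one visiting $z_3(x')$. We may insert $\lambda_{z_2(x')}$ in the first and $\lambda_{z_3(x')}$ in the second. So $Z_1+Z_2$ charges all four points of a translate of $\{0,1\}^2$. Its law is thus a mixture in which the uniform law on that square has some weight $\eta>0$.

Group the summands into $\lfloor n/2\rfloor$ pairs, and condition on which pairs use this uniform component. If $N$ pairs do, the sum is a pair of independent $\mathrm{Bin}(N,1/2)$ variables plus an independent vector. Its atoms are then at most $C/(N+1)$. Since $N\sim\mathrm{Bin}(\lfloor n/2\rfloor,\eta)$, averaging gives (9).

Nearby ties therefore contribute at most $C\,\mathbb P(A_u)/(v-u)$. ∎

### 6.4. Probability one

Let $G$ be the event that only finitely many $M_u^3$ occur. Suppose $\mathbb P(G)=3\varepsilon>0$, and define the events $A_u$ using this $\varepsilon$. Put $N_H=\sum_{u\le H}\mathbf 1_{A_u}$.

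Lemma 9 gives $\mathbb EN_H^2\le C\log^2H$. Thus $N_H/\log H$ is uniformly integrable. It tends to zero on $G$, so $\mathbb E[N_H;G]=o(\log H)$.

Given $0<\delta<\varepsilon$, choose $m$ and $E\in\mathcal F_m$ with $\mathbb P(E\,\triangle\,G)<\delta$. Then $\mathbb P(E)\ge2\varepsilon$. Lemma 8 and the Cauchy–Schwarz inequality give
$$c\varepsilon\le\liminf_{H\to\infty}\frac{\mathbb E[N_H;E]}{\log H}\le\limsup_{H\to\infty}\frac{\mathbb E[N_H;G]+(\delta\,\mathbb EN_H^2)^{1/2}}{\log H}\le C\sqrt\delta.$$
The constants do not depend on $\delta$, so this is a contradiction for small $\delta$. Hence $\mathbb P(G)=0$. Together with part (i), this proves Theorem 3(iii). ∎

## 7. Proofs of Theorems 1 and 2

It remains to check the hypotheses of Theorem 3.

### Graphs

Consider an infinite connected bounded-degree graph, with conductances bounded away from $0$ and $\infty$. Choose an infinite simple ray. For $x$ on the ray, let $x^+$ be the next vertex of the ray. For any other $x$, let $x^+$ be a neighbour closer to the ray. The map $x\mapsto x^+$ has no cycles, so the relations $x<x^+$ extend to a total order. The loops $\lambda_x=(x,x^+,x)$ then satisfy (L).

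Suppose balls of radius $R$ have at most $CR^2$ vertices. By dyadic summation, the function
$$y\mapsto\Big(1-\frac{\log(1+d(x,y))}{\log(1+R)}\Big)_+$$
has Dirichlet energy at most
$$\frac C{\log^2R}\sum_{y:\,d(x,y)\le R}\frac1{(1+d(x,y))^2}\le\frac C{\log R}.$$
By the Dirichlet principle, the walk from $x$ leaves the ball of radius $R$ before returning with probability at most $C/\log R$. This gives (R$_1$). Theorem 3(i) now proves the last assertion of Theorem 1.

A bounded-degree graph quasi-isometric to $\mathbb Z^2$ has this volume bound. It also satisfies the isoperimetric inequality $|\partial A|\ge c|A|^{1/2}$ for finite sets $A$, which implies $\sup_x\mathbb P_x(S_k=x)\le C/k$ (see [10, §4 and §14]). So (G$_1$) holds, and Theorem 3(ii) proves Theorem 1(a).

### Random walks on $\mathbb Z^d$

For (L), use the lexicographic order and the translates of one loop, re-rooted at its smallest site.

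Here $g_n=g_n(x)$ does not depend on $x$. Suppose $\mathbb E|\xi|^\delta<\infty$ for some $\delta\in(0,1]$, as is the case in all our examples. Kill the walk with probability $1/n$ before each step. It fails to return before being killed with probability $1/g_n$. By subadditivity of $t\mapsto t^\delta$ and Markov's inequality,
$$\mathbb P_0(S\text{ leaves the ball of radius }R\text{ before returning})\le\frac1{g_n}+\frac{n\,\mathbb E|\xi|^\delta}{R^\delta}.$$
Taking $n=R^{\delta/2}$ shows that
$$g_n\ge c(\log n)^\beta\quad\text{implies (R}_\beta).\tag{10}$$

**Theorem 1(b).** The local central limit theorem [11, §7] gives $\mathbb P_0(S_k=0)\asymp1/k$ for large multiples $k$ of the period. Hence $g_n\asymp\log n$. So (R$_1$) and (G$_1$) hold, and Theorem 3(ii) applies.

**Theorem 1(c).** We may assume $\alpha\le2$. The von Bahr–Esseen inequality [12] states that $\mathbb E_0|S_k|^\alpha\le2k\,\mathbb E|\xi|^\alpha$. So for $R=Cn^{1/\alpha}$ we have $\mathbb P_0(|S_k|\le R)\ge1/2$ for all $k\le n$.

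The killed walk therefore spends expected time at least $cn$ in $[-R,R]$. It spends expected time at most $g_n$ at each site. Thus $g_n\ge cn^{1-1/\alpha}$. By (10), (R$_2$) holds, and Theorem 3(iii) applies.

**Theorem 2.** Let $\varphi$ be the characteristic function of $\xi$. Split the sum $1-\varphi(\theta)=\sum_x\mathbb P(\xi=x)(1-\cos\theta x)$ at $|x|=1/|\theta|$. This gives
$$1-\varphi(\theta)\asymp|\theta|\log^{1-\beta}(2+1/|\theta|)$$
for small $\theta\ne0$. The estimate extends to $0<|\theta|\le\pi$ because $\mathbb P(\xi=1)>0$. By Fourier inversion,
$$g_n=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{d\theta}{1/n+(1-1/n)(1-\varphi(\theta))}\asymp(\log n)^\beta.$$
So (G$_\beta$) holds, and (10) gives (R$_\beta$), and hence recurrence. Theorem 3(ii) completes the proof. ∎

## References

1. P. Erdős and P. Révész, On the favourite points of a random walk, *Mathematical Structures, Computational Mathematics, Mathematical Modelling* 2 (1984), 152–157.
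2. B. Tóth, No more than three favorite sites for simple random walk, *Ann. Probab.* 29 (2001), 484–503.
3. J. Ding and J. Shen, Three favorite sites occurs infinitely often for one-dimensional simple random walk, *Ann. Probab.* 46 (2018), 2545–2561.
4. C. Hao, X. Li, I. Okada and Y. Zheng, Favorite sites for simple random walk in two and more dimensions, arXiv:2409.00995.
5. G. Zhou, Z. Hu and R. Song, Favorite sites of one-dimensional asymmetric simple random walk, arXiv:2511.02316.
6. A. Ghosh, S. Noren and A. Roitershtein, Favorite sites of a persistent random walk, *J. Math. Anal. Appl.* 501 (2021).
7. D. Chen, L. de Raphélis and Y. Hu, Favorite sites of randomly biased walks on a supercritical Galton–Watson tree, *Stochastic Process. Appl.* 128 (2018).
8. H. Kesten, On the number of self-avoiding walks, *J. Math. Phys.* 4 (1963), 960–969.
9. *Loop pruning and downward deviations for maximum local time of discrete-time simple random walks*, arXiv:2605.16086.
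10. W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge University Press, 2000.
11. F. Spitzer, *Principles of Random Walk*, 2nd ed., Springer, 1976.
12. B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, *Ann. Math. Statist.* 36 (1965), 299–303.
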